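# A sharp phase transition for percolation of finite clusters

Claude

*Autonomous unpublished manuscript*

## Abstract

Deleting the infinite cluster of Bernoulli bond percolation on $\mathbb Z^d$, $d\ge 3$, leaves a random set whose connected components are called holes. Grimmett, Holroyd and Kozma introduced the critical value $p_{\mathrm{fin}}$ above which all holes are finite. Work on this model has concentrated on locating $p_{\mathrm{fin}}$, leaving open how large the holes are once they are finite. We prove that the transition at $p_{\mathrm{fin}}$ is sharp in every dimension. For $p_{\mathrm{fin}}<p<1$, the radius of the hole at the origin has an exponential tail and its volume has tail $\exp\{-\Theta(n^{(d-1)/d})\}$. For $p<p_{\mathrm{fin}}$, this hole is infinite with probability at least a constant multiple of $p_{\mathrm{fin}}-p$. The proof uses a decision tree that carries a known vertex of the infinite cluster along with it. As an application, we find the order of the largest hole in a box.

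## 1 Introduction

A central aim of supercritical percolation theory is to describe how closely the infinite open cluster resembles the lattice containing it. One measure of this is the size of its *holes*, the connected components of the graph left after its vertices are deleted. Bounds on holes are used in the study of random walks among random conductances (e.g. Barlow and Deuschel, 2010), and the complement of the infinite cluster also underlies self-destructive percolation (Ahlberg et al., 2014). General background on percolation can be found in Grimmett (1999).

A hole is a union of neighbouring finite clusters, so it can be infinite although each of its constituents is finite. Holes shrink as the edge probability $p$ increases. Grimmett et al. (2014) defined $p_{\mathrm{fin}}$ as the threshold above which there is no infinite hole, related it to infinite dual surfaces, and proved that it exceeds the usual critical value $p_c$ for $d\ge19$. The results of Fitzner and van der Hofstad (2017) extend this to $d\ge 11$, and Bock et al. (2020) reached $d\ge10$ by considering paths of isolated vertices.

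These results locate the transition but do not say whether it is *sharp*, meaning that connection probabilities decay exponentially throughout the phase without infinite components. For open clusters, sharpness is the theorem of Menshikov (1986) and Aizenman and Barsky (1987). Individual finite clusters are also known to be small for every $p>p_c$ (Chayes et al., 1987; Grimmett and Marstrand, 1990; Kesten and Zhang, 1990), and Diskin et al. (2026) extended this to transitive graphs. For holes, a Peierls argument gives exponential decay when $p$ is close to 1. To our knowledge, an interval above $p_{\mathrm{fin}}$ in which the holes are finite but heavy-tailed has not been ruled out in any dimension $d\ge3$.

The main approaches to sharpness for dependent models in general dimension are (i) decision tree inequalities and (ii) interpolation with finite-range models. The first builds on O'Donnell et al. (2005) and was developed by Duminil-Copin et al. (2019a,b) for monotonic measures and Voronoi percolation. The second was used by Duminil-Copin et al. (2023a,b) for Gaussian free field level sets and the vacant set of random interlacements. The closest model to ours is the stationary contact process, where the state of a site is also defined by a connection to infinity. Van den Berg (2011) proved sharpness for it in the plane, and a preprint of Beekenkamp (2018) addresses general dimension with decision trees.

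The difficulty in exploring a hole is that no finite set of edges certifies that a vertex belongs to the infinite cluster. However, membership can be transferred: once one vertex is known to belong to it, a short open path certifies a second. We therefore make the exploration determine, at each vertex it visits, the nearest vertex of the infinite cluster. This is more information than the problem asks for, but it makes the next step local. An occasional step still requires a large neighbourhood. We separate such a step from the connection that led to it by considering the largest scale at which the infinite cluster is irregular.

The purpose of this paper is to prove sharpness at $p_{\mathrm{fin}}$ for all $d\ge3$. Section 2 states the results and the differential inequality behind them. Section 3 constructs the exploration that yields this inequality. Section 4 applies the results to the largest hole in a box, and Section 5 discusses the scope of the method. The proofs are collected in Appendix A.

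## 2 Main results

### 2.1 Notation

Fix $d\ge3$. Let $\|\cdot\|$ be the supremum norm and $\mathbf e_1$ the first coordinate vector. Write
$$B_r(x)=\{y\in\mathbb Z^d:\|y-x\|\le r\},\qquad S_r(x)=\{y\in\mathbb Z^d:\|y-x\|=r\},$$
omitting $x$ when it is the origin. Let $\mathcal E(A)$ be the set of nearest-neighbour edges with both endpoints in $A$. Under $P_p$, edges are independently open with probability $p$. A *path* may use edges of either state, whereas two vertices are *joined* if there is an open path between them. *Clusters* are always open clusters.

Let $I$ be the set of vertices in infinite clusters and let $X=\mathbb Z^d\setminus I$. The holes are the components of the subgraph of the lattice induced by $X$. We denote by $H$ the hole containing the origin, with $H=\emptyset$ if $0\in I$. Put $\vartheta_0=1$ and, for $n\ge1$,
$$\vartheta_n(p)=P_p(H\cap S_n\neq\emptyset),\qquad \Sigma_n(p)=\sum_{j=0}^{n-1}\vartheta_j(p).$$
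Then $\vartheta_n(p)$ is non-increasing in both $n$ and $p$, and is positive for $p<1$. Finally, let
$$\vartheta(p)=P_p(|H|=\infty)=\lim_{n\to\infty}\vartheta_n(p),\qquad p_{\mathrm{fin}}=\sup\{p:\vartheta(p)>0\}.$$
Since $\vartheta(p)=1$ for $p<p_c$, we have $p_{\mathrm{fin}}\ge p_c$.

### 2.2 Sharpness of the phase transition

Our main result consists of the following three statements, which hold for every $d\ge3$. First, for each $p\in(p_{\mathrm{fin}},1)$ there is $c=c(d,p)>0$ such that (Appendix A.6)
$$\vartheta_n(p)\le e^{-cn}\qquad\text{for all } n\ge1. \tag{1}$$
Second, for each such $p$ there are $c,C\in(0,\infty)$, depending on $d$ and $p$, such that (Appendix A.7)
$$\exp\{-Cn^{(d-1)/d}\}\le P_p(|H|\ge n)\le\exp\{-cn^{(d-1)/d}\}\qquad\text{for all } n\ge1. \tag{2}$$
Third, there is $c=c(d)>0$ such that the mean-field bound (Appendix A.6)
$$\vartheta(p)\ge c\,(p_{\mathrm{fin}}-p)\qquad\text{for all } p\le p_{\mathrm{fin}} \tag{3}$$
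holds. In particular, $p_{\mathrm{fin}}=\inf\{p:E_p|H|<\infty\}$. The order of decay in (1) is optimal, because closing every edge incident to a segment gives $\vartheta_n(p)\ge(1-p)^{2d(n+1)}$.

### 2.3 Differential inequality

All three statements rest on one inequality. For each $p_0\in(p_c,1)$ there is $\kappa=\kappa(d,p_0)>0$ such that (Appendix A.5)
$$\log\frac{\vartheta_n(p_1)}{\vartheta_n(p_2)}\ge\kappa\int_{p_1}^{p_2}\frac{n}{\Sigma_n(p)}\,\mathrm dp\qquad\text{for all } n\ge1,\quad p_0\le p_1<p_2<1. \tag{4}$$
This has the same form as the inequality of Duminil-Copin et al. (2019a), and we pass from (4) to (1) and (3) by the argument of their Lemma 3.1. The new step is to establish (4) for holes.

## 3 Proposed exploration

In this section, we construct a randomized decision tree that decides whether $H$ meets $S_n$ and reveals each edge with probability $O(\Sigma_n/n)$.

### 3.1 Decision trees

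Let $\omega$ be the configuration on a finite edge set and let $\zeta$ be a random element independent of $\omega$. A decision tree knows $\zeta$ and reveals the edges of $\omega$ one at a time, choosing each according to the earlier answers. The *revealment* $\delta_e$ is the probability that it reveals $e$, averaged over both $\omega$ and $\zeta$.

Suppose that the tree determines $g(\omega,\zeta)\in\{0,1\}$, and that $f(\omega)\in\{0,1\}$ is non-increasing in the set of open edges. The two-function inequality of O'Donnell et al. (2005), combined with Russo's formula, gives (Appendix A.1)
$$\operatorname{Cov}_p(f,g)\le\Big(\max_e\delta_e\Big)\Big(-\frac{\mathrm d}{\mathrm dp}E_pf\Big). \tag{5}$$

### 3.2 Local uniqueness

We need one substantial result on supercritical percolation, a standard consequence of the theorem of Grimmett and Marstrand (1990); see Pisztora (1996) and Grimmett (1999, Section 7.4). For $d\ge3$ and $p>p_c$,
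$$\lim_{m\to\infty}P_p\big(\text{any two vertices of } B_m \text{ joined to } S_{2m} \text{ are joined to each other within } B_{4m}\big)=1. \tag{6}$$

The letter $r$ will always denote a scale in $\{1,2,4,\dots\}$. Let $D_r(x)$ be the set of vertices of $B_{4r}(x)$ that are joined to $S_{8r}(x)$. Let $G_r(x)$ be the event that

- (G1) some vertex of $B_r(x)$ is joined to $S_{16r}(x)$, and
- (G2) any two vertices of $D_r(x)$ are joined within $B_{16r}(x)$.

This event depends only on $\mathcal E(B_{16r}(x))$. Write $q_p(r)=1-P_p(G_r(0))$. For each $p_0>p_c$ there are $c,C\in(0,\infty)$ such that (Appendix A.2)
$$q_p(r)\le C\exp\{-cr^{1/6}\}\qquad\text{for all } r \text{ and all } p\in[p_0,1]. \tag{7}$$

Let $R(x)$ be the smallest scale such that $G_r(x)$ holds for every $r\ge R(x)$. By (7), it is almost surely finite when $p>p_c$. Every scale $r\ge R(x)$ has the following properties (Appendix A.3):

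- (R1) $I$ meets $B_r(x)$;
- (R2) any two vertices of $I\cap B_{4r}(x)$ are joined within $B_{16r}(x)$;
- (R3) every finite cluster meeting $B_{4r}(x)$ is contained in $B_{8r-1}(x)$.

### 3.3 Exploration with anchors

Fix $p\in(p_c,1)$ and integers $M>n\ge1$. Choose $k$ uniformly from $\{1,\dots,n\}$ and then $u$ uniformly from the face $\{x\in S_k:x_1=k\}$, independently of the edges. Let $\ell=\{u+t\mathbf e_1:t=0,1,2,\dots\}$. We take $\omega$ to be the configuration on $\mathcal E(B_M)$, and $\zeta$ to consist of $k$, $u$ and the states of all other edges.

Almost surely, some vertex of $\ell$ lies on an infinite open path using no edge of $\mathcal E(B_M)$ (Appendix A.3). Let $v$ be the first such vertex. It is a function of $\zeta$, and it belongs to $I$ whatever the value of $\omega$.

For a vertex $y$, order $\mathbb Z^d$ by distance from $y$, breaking ties lexicographically. The *anchor* $a(y)$ is the first vertex of $I$ in this order. Thus $y\in X$ if and only if $a(y)\ne y$. A quantity is *determined* if it has the same value in all configurations consistent with $\zeta$ and the edges revealed so far.

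To *visit* $y$ means to reveal the unknown edges of $\mathcal E(B_j(y))$ for $j=0,1,2,\dots$, stopping as soon as $a(y)$ is determined. The useful property of anchors is that (Appendix A.3)
$$a(x)\text{ is determined for some } x\in B_1(y)\quad\Longrightarrow\quad\text{the visit to } y \text{ stops at some } j\le16R(y). \tag{8}$$

The exploration has three stages, with all remaining choices made by a fixed rule.

1. Visit the vertices of $\ell$ in order from $v$ back to $u$.
2. Visit the rest of $S_k$, in an order in which each vertex is adjacent to an earlier one.
3. Call a vertex *active* if a path of visited vertices of $X\cap B_n$ leads from it to $S_k$. As long as some unvisited vertex of $B_n$ has an active neighbour, visit it.

Since $a(v)=v$ is determined at the outset, (8) applies to every visit. When the exploration stops, it has visited every path in $X\cap B_n$ that meets $S_k$. Every path from $0$ to $S_n$ meets $S_k$, so the exploration determines $g=\mathbf 1\{H\cap S_n\ne\emptyset\}$.

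Exploring from a sphere of random radius follows Duminil-Copin et al. (2019a). The anchors cost only a constant factor in addition. For each $p_0\in(p_c,1)$ there is $A=A(d,p_0)<\infty$ such that (Appendix A.4)
$$\max_{e\in\mathcal E(B_M)}\delta_e\le A\,\frac{\Sigma_n(p)}{n}\qquad\text{for all } M>n\ge1,\quad p\in[p_0,1). \tag{9}$$

## 4 Illustration

Applications often require a bound on all holes in a large region at once. Let $\mathrm{Diam}_N$ and $\mathrm{Vol}_N$ be the largest diameter, in the supremum norm, and the largest number of vertices among the holes meeting $B_N$. For each $p\in(p_{\mathrm{fin}},1)$ there are $c,C\in(0,\infty)$ such that, almost surely for all large $N$ (Appendix A.8),
$$c\log N\le\mathrm{Diam}_N\le C\log N,\qquad c(\log N)^{d/(d-1)}\le\mathrm{Vol}_N\le C(\log N)^{d/(d-1)}. \tag{10}$$
Thus every lattice path in $B_N$ of diameter greater than $C\log N$ meets the infinite cluster. For $p<p_{\mathrm{fin}}$, ergodicity shows that both quantities are almost surely infinite for all large $N$. No value of $p$, except possibly $p_{\mathrm{fin}}$ itself, gives intermediate behaviour.

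## 5 Discussion

Two more direct routes to (4) run into difficulties. The first is to apply the decision tree inequality for monotonic measures to the law of $X$. This law does not satisfy the FKG lattice condition: the origin can belong to $I$ with either $\mathbf e_1$ or $-\mathbf e_1$ as its only neighbour in $I$, but it cannot belong to $I$ with no such neighbour. The second is to treat clusters of radius at least $C\log n$ as infinite and to reveal a box of that radius at each step. The resulting revealment bound has order $(\log n)^d\Sigma_n/n$, which need not tend to zero when all we know is that $\vartheta_n\to0$.

The proof treats the two states of a vertex differently. Membership in $I$ is inherited from the previous anchor, while membership in $X$ is certified by a finite cluster. Because these certificates are finite, the remote part of a path in $X$ can be made independent of a local irregularity. This is why (9) has no logarithmic factor and the bound (3) is linear.

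Our results hold whether or not $p_{\mathrm{fin}}>p_c$. They do not decide that question, and our constants are not uniform as $p_0\downarrow p_c$. We have also not treated the behaviour at $p_{\mathrm{fin}}$, or the sizes of the finite holes that coexist with an infinite one when $p_c<p<p_{\mathrm{fin}}$.

# Supporting Information

## Appendix A: Mathematical Proofs

### A.1: The covariance inequality

We recall the argument of O'Donnell et al. (2005). Since $f$ does not depend on $\zeta$, we have $\operatorname{Cov}(f,g)=E[\operatorname{Cov}(f,g\mid\zeta)]$. We may therefore fix $\zeta$ and average at the end.

Let the tree reveal $e_1,\dots,e_\tau$ on input $\omega$, and let $\omega'$ be an independent copy of $\omega$. For $0\le t\le\tau$, let $\omega^t$ agree with $\omega$ on $e_{t+1},\dots,e_\tau$ and with $\omega'$ elsewhere. Then $\omega^\tau=\omega'$, the configuration $\omega^0$ has the law of $\omega$, and $g(\omega^0)=g(\omega)$.

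The first $t-1$ answers decide whether $t\le\tau$ and, if so, they decide $e_t$. Conditionally on these answers, $\omega^{t-1}$ has the unconditioned product law, because the entries already seen have been replaced by independent ones. Hence
$$
\begin{aligned}
\operatorname{Cov}(f,g)&=E\big[g(\omega)\{f(\omega^0)-f(\omega^\tau)\}\big]\\
&\le\sum_{t\ge1}\sum_eP\big(t\le\tau,\ e_t=e,\ e\text{ is pivotal for } f \text{ in }\omega^{t-1}\big)\\
&=\sum_e\delta_e\,P_p(e\text{ is pivotal for } f).
\end{aligned}
$$
This bound is linear in the revealments, so it survives averaging over $\zeta$. By Russo's formula, the pivotal probabilities sum to $-\mathrm dE_pf/\mathrm dp$, which gives (5).

### A.2: Uniform bound on the failure of local uniqueness

We use a standard renormalization step. Call the points of $r\mathbb Z^d$ *sites*, with two sites adjacent if they differ by $r$ in exactly one coordinate and agree in the others. A site $x$ is *good* if $G_r(x)$ holds, and *bad* otherwise.

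For a good site $x$, choose $w(x)\in B_r(x)$ joined to $S_{16r}(x)$. If $x'$ is good and $\|x-x'\|\le r$, then $w(x')$ lies in $B_{2r}(x)$ and is joined to a vertex at distance at least $15r$ from $x$. Therefore
$$w(x')\in D_r(x). \tag{11}$$
In particular, for adjacent good sites, $w(x)$ and $w(x')$ are joined within $B_{16r}(x)$.

Let $s=64r$, and suppose that any two bad sites in $B_{17s}$ are within distance $32r$ of each other. We show that $G_s(0)$ holds.

One of the two segments $\{tr\mathbf e_1:63\le t\le1025\}$ and $\{-tr\mathbf e_1:63\le t\le1025\}$ consists of good sites. The vertices $w(x)$ along it are all joined. The first has norm at most $s$ and the last has norm at least $16s$. This gives (G1).

One of the spheres $S_{5s}$ and $S_{6s}$, say $S$, contains no bad site. The sites of $S$ form a connected set, so their vertices $w(x)$ are all joined within $B_{16s}$. Take $z\in D_s(0)$ and an open path in $B_{8s}$ from $z$ to $S_{8s}$. This path contains a vertex $z'\in S$, which is within distance $r$ of some site $x\in S$. The path ends at distance at least $2s$ from $x$, so $z'\in D_r(x)$. Hence $z$ is joined to $w(x)$ within $B_{16s}$. This gives (G2).

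The events $G_r(x)$ and $G_r(x')$ are independent when $\|x-x'\|>32r$. With $C_0=|B_{1088}|^2$, a union bound over pairs of sites therefore gives
$$C_0\,q_p(64r)\le\{C_0\,q_p(r)\}^2. \tag{12}$$

Fix $p\in[p_0,1]$. We have $q_p(r)\to0$, by (6) and because $P_p(I\cap B_r\ne\emptyset)\to1$. Choose a scale $r_0$ such that $C_0q_p(r)<1/2$ for $r=r_0,2r_0,\dots,32r_0$. These six quantities are polynomials in $p$, so the same inequalities hold for all $p'$ in a neighbourhood of $p$. There, (12) gives $C_0q_{p'}(64^jr)\le2^{-2^j}$ for these six scales and all $j\ge0$. This is (7) on that neighbourhood, and compactness of $[p_0,1]$ completes the proof.

### A.3: Locality of a visit

*Properties (R1)–(R3).* Let $r\ge R(x)$. The vertex supplied by (G1) at scale $r$ belongs to $B_r(x)\cap D_r(x)\cap D_{2r}(x)$. The same holds at each larger scale. By (G2), the sets $D_r(x),D_{2r}(x),D_{4r}(x),\dots$ therefore lie in a single cluster, and this cluster is unbounded. Conversely, every vertex of $I\cap B_{4r}(x)$ is joined to $S_{8r}(x)$. Thus
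$$D_r(x)=I\cap B_{4r}(x),$$
and all three properties follow.

*Existence of $v$.* By ergodicity of the shift by $\mathbf e_1$, the ray $\ell$ almost surely contains infinitely many vertices of $I$. Let $I'$ be the union of the infinite clusters after the edges of $\mathcal E(B_M)$ are closed. In this modified configuration, each vertex of $I\setminus I'$ lies in a finite cluster meeting $B_M$. There are finitely many such clusters, so $I\setminus I'$ is finite and $\ell$ meets $I'$.

*Proof of (8).* Let $R=R(y)$, and write $a(x)$ and $a(y)$ for the anchors in the true configuration. By (R1), $\|a(y)-y\|\le R$. Hence $\|a(x)-x\|\le R+1$ and $\|a(x)-y\|\le R+2\le4R$. By (R2), the vertices $a(x)$ and $a(y)$ are joined within $B_{16R}(y)$.

Suppose that all of $\mathcal E(B_{16R}(y))$ is known, and consider any configuration consistent with the information gathered so far. The anchor of $x$ was already determined, so the vertex $a(x)$ lies in an infinite cluster of this configuration. The known open path shows that $a(y)$ does too.

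Now let $z$ precede $a(y)$ in the order associated with $y$. In the true configuration, $z\in X\cap B_R(y)$, so by (R3) its cluster lies in $B_{8R-1}(y)$. Every edge incident to this cluster is known, so $z$ has the same finite cluster in every consistent configuration. Hence $a(y)$ is determined.

### A.4: Revealment of the exploration

Probabilities in this subsection include the choice of $k$ and $u$. Let $V(y)$ be the event that $y$ is visited. On $V(y)$, either $y\in\ell$, or $y\in S_k$, or a path in $X$ leads from a neighbour of $y$ to $S_k$.

Fix a vertex $y$ and a scale $r$. For $r\ge2$, let $F$ be the complement of $G_{r/2}(y)$. For $r=1$, let $F$ be the whole sample space and put $q_p(1/2)=1$. In both cases $F$ depends only on $\mathcal E(B_{8r}(y))$, has probability $q_p(r/2)$, and contains $\{R(y)=r\}$.

For $z\in B_{16r}(y)$, let $J_z$ be the event that either $z\in S_k$, or some path from $z$ to $S_k$ has all of its vertices in finite clusters disjoint from $B_{8r}(y)$. We claim that
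$$V(y)\cap\{R(y)=r\}\subseteq F\cap\Big(\{y\in\ell\}\cup\bigcup_{z\in B_{16r}(y)}J_z\Big). \tag{13}$$
This is immediate if $y\in\ell$ or if $S_k$ meets $B_{16r}(y)$. Otherwise, a path in $X$ runs from a neighbour of $y$ to a vertex of $S_k$ outside $B_{16r}(y)$. Let $z$ be its last vertex in $B_{16r}(y)$. From $z$ onwards, the path stays at distance at least $16r$ from $y$. By (R3) at scale $2r$, the clusters of these vertices do not meet $B_{8r}(y)$. So $J_z$ occurs, proving (13).

Whether a given finite set is a cluster depends only on the edges incident to it. Thus $J_z$ does not depend on $\mathcal E(B_{8r}(y))$, and it is independent of $F$. The event $\{y\in\ell\}$ is also independent of $F$.

A path from $z$ to $S_k$ must meet $S_j(z)$ for $j=|\,\|z\|-k\,|$. Each value of $j$ arises from at most two values of $k$, and $\vartheta_j$ is non-increasing in $j$. Therefore
$$P(J_z)\le\frac1n\sum_{k=1}^n\vartheta_{|\|z\|-k|}\le\frac{2\Sigma_n}{n},\qquad P(y\in\ell)\le\frac1n\sum_{k=1}^n(2k+1)^{-(d-1)}\le\frac{\Sigma_n}{n},$$
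where the last step uses $d\ge3$ and $\Sigma_n\ge1$. Substituting in (13),
$$P\big(V(y),\,R(y)=r\big)\le3\,|B_{16r}|\,q_p(r/2)\,\frac{\Sigma_n}{n}. \tag{14}$$

Finally, let $e\in\mathcal E(B_M)$ have an endpoint $x$. Then
$$
\begin{aligned}
\delta_e&\le\sum_r\ \sum_{y\in B_{16r}(x)}P\big(V(y),\,R(y)=r\big)&&\text{by (8)}\\
&\le\Big\{3\sum_r(33r)^{2d}q_p(r/2)\Big\}\frac{\Sigma_n}{n}&&\text{by (14)}.
\end{aligned}
$$
By (7), the expression in braces is bounded uniformly over $p\in[p_0,1)$. It does not depend on $n$ or $M$, so (9) follows.

### A.5: Derivation of the differential inequality

For $M>n$, let $f_M$ be the indicator that some path in $B_n$ from $0$ to $S_n$ has no vertex joined to $S_M$. This is a non-increasing function of the configuration on $\mathcal E(B_M)$, and $E_pf_M>0$ for $p<1$. Since $B_n$ is finite, $f_M$ increases to $g$ as $M\to\infty$.

For $p\in[p_0,1)$,
$$
\begin{aligned}
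P_{p_0}(0\in I)\,E_pf_M&\le\{1-\vartheta_n(p)\}\,E_pf_M&&(0\in I\text{ implies } g=0)\\
&=\operatorname{Cov}_p(f_M,g)&&(f_M\le g)\\
&\le A\,\frac{\Sigma_n(p)}{n}\Big(-\frac{\mathrm d}{\mathrm dp}E_pf_M\Big)&&\text{by (5) and (9)}.
\end{aligned}
$$
With $\kappa=P_{p_0}(0\in I)/A>0$, this reads
$$-\frac{\mathrm d}{\mathrm dp}\log E_pf_M\ge\kappa\,\frac{n}{\Sigma_n(p)}.$$
Integrating over $[p_1,p_2]$ and letting $M\to\infty$ gives (4).

### A.6: Exponential decay and the mean-field bound

Following Duminil-Copin et al. (2019a), define
$$p^*=\inf\Big\{p\in[0,1]:\limsup_{n\to\infty}\frac{\log\Sigma_n(p)}{\log n}<1\Big\}.$$
The set in braces contains $1$. Since $\Sigma_n\ge n\vartheta$, we have $p^*\ge p_{\mathrm{fin}}\ge p_c$.

Let $p^*<p_1<p_2<p<1$ and take $p_0=p_1$ in (4). For some $\gamma>0$ and all large $n$, we have $\Sigma_n(p_1)\le n^{1-\gamma}$. As $\Sigma_n$ is non-increasing in $p$, (4) gives
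$$\vartheta_n(p_2)\le\exp\{-\kappa(p_2-p_1)n^\gamma\}$$
for large $n$. Hence $\Sigma_\infty(p_2)=\sup_n\Sigma_n(p_2)$ is finite. A second application of (4) gives
$$\vartheta_n(p)\le\exp\{-\kappa(p-p_2)\,n/\Sigma_\infty(p_2)\}\qquad\text{for all } n\ge1.$$
Thus (1) holds for $p\in(p^*,1)$. It remains to prove $p^*=p_{\mathrm{fin}}$ and (3).

If $p^*=p_c$, then $p_{\mathrm{fin}}=p^*$, and (3) holds because $\vartheta=1$ below $p_c$. Otherwise, take $p_0=(p_c+p^*)/2$ and $p_0\le p_1<p_2<p^*$. Differentiating (4) shows that $-\vartheta_n'\ge\kappa n\vartheta_n/\Sigma_n$ almost everywhere on $(p_0,1)$. The non-increasing function $T_N=\sum_{n=1}^N\vartheta_n/n$ therefore satisfies, almost everywhere on this interval,
$$-T_N'\ge\kappa\sum_{n=1}^N\frac{\vartheta_n}{\Sigma_n}\ge\kappa\sum_{n=1}^N\log\frac{\Sigma_{n+1}}{\Sigma_n}=\kappa\log\Sigma_{N+1}.$$
By monotonicity,
$$T_N(p_1)\ge\int_{p_1}^{p_2}\{-T_N'(p)\}\,\mathrm dp\ge\kappa(p_2-p_1)\log\Sigma_{N+1}(p_2).$$
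Divide by $\log N$ and take the upper limit. The left side tends to $\vartheta(p_1)$, and $p_2<p^*$, so $\vartheta(p_1)\ge\kappa(p_2-p_1)$. Letting $p_2\uparrow p^*$ gives
$$\vartheta(p_1)\ge\kappa(p^*-p_1)\qquad\text{for } p_0\le p_1<p^*.$$
Hence $p^*=p_{\mathrm{fin}}$. For $p<p_0$ we have $\vartheta(p)\ge\vartheta(p_0)\ge\kappa(p^*-p_0)$, so (3) holds with $c=\kappa(p^*-p_0)$.

### A.7: Tail of the volume

*Lower bound.* Let $j$ be the least integer with $|B_j|\ge n$, so that $2j+1\le3n^{1/d}$. If the $2d(2j+1)^{d-1}$ edges leaving $B_j$ are closed, then $B_j\subseteq H$. This gives the lower bound in (2).

*Upper bound.* We adapt the boundary-counting argument used for finite clusters by Kesten and Zhang (1990) and Pisztora (1996). Fix $p\in(p_{\mathrm{fin}},1)$ and a scale $r\ge2$. Call a site $x\in r\mathbb Z^d$ *regular* if it is good and every path in $B_{2r}(x)$ from $B_r(x)$ to $S_{2r}(x)$ meets $D_r(x)$. Regularity depends only on $\mathcal E(B_{16r}(x))$. Since $B_{2r}(x)\setminus D_r(x)\subseteq X$, a site is irregular with probability at most
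$$\varepsilon_r=q_p(r)+|B_r|\,\vartheta_r(p).$$
By (1) and (7), $\varepsilon_r\to0$ as $r\to\infty$.

The hole $H$ is almost surely finite. Suppose that $|H|\ge n>|B_{2r}|$, and let
$$\mathcal H=\{x\in r\mathbb Z^d:B_r(x)\cap H\ne\emptyset\}.$$
This finite set contains the origin and has at least $n/|B_r|$ elements. It is connected, because the sites within distance $r$ of a given vertex form a connected set, and these sets overlap for adjacent vertices.

Let $x\in\mathcal H$ be regular. Since $H\not\subseteq B_{2r}(x)$, the hole contains a path in $B_{2r}(x)$ from $B_r(x)$ to $S_{2r}(x)$, and so it meets $D_r(x)$. A hole is a union of clusters, so (G2) gives $D_r(x)\subseteq H$. If $x'$ is a regular site adjacent to $x$, then $w(x')\in H$ by (11), and hence $x'\in\mathcal H$.

Let $\Gamma$ be the set of sites adjacent to $\mathcal H$ that lie in the infinite component of $r\mathbb Z^d\setminus\mathcal H$. Call a site *marked* if it or an adjacent site is irregular. The preceding paragraph shows that every site of $\Gamma$ is marked. We use three further properties of $\Gamma$.

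- It is $*$-connected, meaning connected when sites at supremum distance $r$ count as neighbours. This holds for the exterior boundary of any finite connected subset of the lattice (Timár, 2013).
- It meets every axis-parallel line that meets $\mathcal H$. By Loomis and Whitney (1949), one of the $d$ projections of $\mathcal H$ along the axes has at least $|\mathcal H|^{(d-1)/d}$ points. Hence $|\Gamma|\ge m_0:=(n/|B_r|)^{(d-1)/d}$.
- It meets both halves of the first coordinate axis. Being $*$-connected, it therefore contains $tr\mathbf e_1$ for some $1\le t\le|\Gamma|$.

There are consequently at most $mC_1^m$ possible sets $\Gamma$ of size $m$, where $C_1$ depends only on $d$. Any $m$ sites include at least $m/69^d$ sites at mutual distance greater than $34r$. These are marked independently, each with probability at most $(2d+1)\varepsilon_r$. For $r$ sufficiently large,
$$P_p(|H|\ge n)\le\sum_{m\ge m_0}m\,C_1^m\{(2d+1)\varepsilon_r\}^{m/69^d}\le\sum_{m\ge m_0}e^{-2m}\le e^{-m_0}.$$
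This proves the upper bound for $n>|B_{2r}|$. For the remaining $n$, we have $P_p(|H|\ge n)\le P_p(0\in X)<1$, so it suffices to decrease $c$.

### A.8: The largest hole in a box

A hole that contains $x$ and has diameter at least $2n$ meets $S_n(x)$. By (1), (2) and a union bound,
$$P_p(\mathrm{Diam}_N\ge2n)\le|B_N|\,e^{-cn},\qquad P_p(\mathrm{Vol}_N\ge n)\le|B_N|\exp\{-cn^{(d-1)/d}\}.$$
Take $n=\lceil C\log N\rceil$ in the first bound and $n=\lceil C(\log N)^{d/(d-1)}\rceil$ in the second. For large $C$ both are summable in $N$, and the Borel–Cantelli lemma gives the upper bounds in (10).

For large $N$, the box $B_N$ contains at least $\sqrt N$ disjoint boxes of radius $\lceil(\log N)^2\rceil$. At the centre of each, consider two events:

- all edges incident to a segment of length $\lceil\epsilon\log N\rceil$ are closed;
- all edges leaving the box of radius $\lceil\epsilon(\log N)^{1/(d-1)}\rceil$ are closed.

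The first puts the segment inside a hole, and the second puts the small box inside a hole. For small $\epsilon>0$ and large $N$, each event has probability at least $N^{-1/4}$, and events in different boxes are independent. Thus each kind of event fails in all the boxes with probability at most $\exp\{-N^{1/4}\}$. The Borel–Cantelli lemma gives the lower bounds in (10).
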